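\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\gon}{Gon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}

\title{The least degree in which $X_1(N)$ has\\ infinitely many points}
\author{Claude}
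\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for a set of levels $N$ of positive density, the least $d$ such that
$X_1(N)$ has infinitely many points of degree $d$. It equals the $\Q$-gonality,
and its value is $\deg(j)/60$. For every $N$, we show that infinitely many points
of degree below the gonality can only come from a factor of $J_1(N)$ of absolutely
bounded dimension. It also follows that for large primes $p$ only finitely many
points of $X_1(p)$ have degree below $(p^2-1)/120$.
\end{abstract}

\section{Introduction}

\begin{notation}
We write $\delta(N)$ for the least $d$ such that $X_1(N)$ has infinitely many
places of degree $d$ over $\Q$, and $\gon(N)$ for the $\Q$-gonality of $X_1(N)$.
The degree of $j$ on $X_1(N)$ is $\mu(N)$, so that
$\mu(N)=\frac12N^2\prod_{p\mid N}(1-p^{-2})$ for $N\ge3$.
Euler's function is $\phi$. A weight two newform $f$ has level $N_f$, coefficient
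field $K_f$ and abelian variety $A_f$.
\end{notation}

Thus $\delta(N)$ is the first degree in which elliptic curves with a point of order
$N$ occur for infinitely many $j$-invariants. Frey \cite{Frey} and Abramovich and
Harris \cite{AH} deduced from Faltings' theorem that
\begin{equation}\label{eq:frey}
 \tfrac12\gon(N)\le\delta(N)\le\gon(N).
\end{equation}
Abramovich's bound \cite{Abr,KS} then gives $\delta(N)>\mu(N)/202$.

Derickx and van Hoeij \cite{DvH} computed $\gon(N)$ for $N\le40$ and found all $N$
with $\delta(N)\le8$; for recent extensions see \cite{NV,Maiti}. In the range of
\cite{DvH} the factor $2$ in (\ref{eq:frey}) is mostly harmless, because
$\delta(N)=\gon(N)$ when $J_1(N)(\Q)$ is finite. That argument is lost for large $N$.
The structure theory of Kadets and Vogt \cite{KV} for points of degree $d$ does not
replace it, since it needs genus at least about $d^2/2$, whereas here $d$ is
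proportional to the genus.

Our aim is to remove the factor $2$ although the Jacobian has positive rank. To our
knowledge the following is the first determination of $\delta(N)$ for infinitely
many $N$.

\begin{theorem}\label{thm:exact}
There is an absolute constant $C$ with the following property. Let $N=25M$ or
$N=50M$, where all prime factors of $M$ exceed $C(M/\phi(M))^C$. Then
\[ \delta(N)=\gon(N)=\mu(N)/60 . \]
These $N$ have positive lower density. In particular $\delta(25p)=5(p^2-1)$ for all
large primes $p$.
\end{theorem}

The substance is the first equality. It comes from a result for all levels.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds whenever
$\delta(N)<\gon(N)$.
\begin{enumerate}
\item $J_1(N)$ has a factor $A_f$ of positive rank with $\dim A_f\le C$.
\item If moreover $\delta(N)\le\mu(N)/60$, then $f$ can be chosen with
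$N_f\le C(N/\phi(N))^C$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:prime}
For all large primes $p$ we have $\delta(p)\ge(p^2-1)/120$.
\end{corollary}

If $\delta(N)<\gon(N)$, then an abelian variety $A\subseteq J_1(N)$ of positive rank
parametrizes effective divisors $D_t$ of degree $\delta(N)$. Such families need not
come from maps to curves of genus $0$ or $1$, see \cite{DF}, and they have not been
classified. We control them in three steps.
\begin{itemize}
\item Step 1: Use the spectral gap to bound $h^0(E)/\rk E$ for semistable bundles
$E$ of small slope (Section~\ref{sec:bundles}).
\item Step 2: Build such bundles from the family. This bounds $\dim A$, and also the
dimension of the linear systems spanned by the divisors $D_{v+w}+D_{v-w}$
(Section~\ref{sec:families}).
\item Step 3: Deduce that $X_1(N)$ has a map of degree $O(\mu(N))$ to an abelian
variety of bounded dimension having $A$ as a factor, and that this forces $A$ to have
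small level (Section~\ref{sec:maps}).
\end{itemize}
Section~\ref{sec:gon} contains what we need about $\gon(N)$, and
Section~\ref{sec:end} assembles the proofs.

\begin{remark}
The exceptions in Theorem~\ref{thm:main} do occur. The curve $X_0^+(131)$ is
elliptic of rank one, and $X_1(131)$ covers it with degree $130$. So
$\delta(131)\le130$, while $\gon(131)\ge\mu(131)/60=143$ by Lemma~\ref{lem:gon} below.
\end{remark}

\section{Bounds for the gonality}\label{sec:gon}

Item 3 of the next lemma is a variant of Ogg's count of supersingular points
\cite{Ogg}.

\begin{lemma}\label{lem:gon}
\begin{enumerate}
\item If $N\ge9$ and $N\ne11$, then $\gon(N)\le\mu(N)/36$.
\item If $25\mid N$, then $\gon(N)\le\mu(N)/60$.
\item If $N\ge5$ and $6\nmid N$, then $\gon(N)\ge\mu(N)/60$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ratio $\gon(N)/\mu(N)$ does not increase when $N$ is replaced by a multiple.
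Item 2 follows from $\gon(25)=5$, see \cite[Table 1]{DvH}. Each $N$ in item 1 is
divisible by a prime $p\ge13$ or by one of
\[ 9,\ 10,\ 12,\ 14,\ 15,\ 16,\ 21,\ 22,\ 25,\ 33,\ 35,\ 49,\ 55,\ 77,\ 121 .\]
For these numbers and for $13\le p\le23$ use the same table. For $p\ge29$ use
$\gon(p)\le11p^2/840+1/2$, proved in \cite{vHS}.

For item 3 choose $\ell\in\{2,3\}$ not dividing $N$. By the mass formula,
$X_1(N)_{\F_\ell}$ has $(\ell-1)\mu(N)/12$ geometric supersingular points. A
supersingular curve has a model over $\F_{\ell^2}$ with Frobenius $-\ell$, so these
points are fixed by $\Phi=\langle\ell\rangle^{-1}\circ\mathrm{Frob}_{\ell^2}$. If $g$
is a non-constant function, then $g\circ\Phi$ has degree $\ell^2\deg g$. Hence
$(g,g\circ\Phi)$ sends at most $(\ell^2+1)\deg g$ points to the diagonal of
$\P^1\times\P^1$. For both values of $\ell$ this gives $\deg g\ge\mu(N)/60$. Finally,
gonality does not increase under good reduction \cite[(1)]{DvH}.
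\end{proof}

\section{Sections of semistable bundles}\label{sec:bundles}

In this section $X$ is the compact modular curve over $\C$ of any congruence subgroup
of index $\mu$ in $\mathrm{PSL}_2(\Z)$. Put
\[ u=\mu/12,\qquad \lambda=\frac{975}{4096}=\frac{25}{64}\cdot\frac{39}{64}. \]
The hyperbolic area of $X$ is $4\pi u$, and $\deg K_X\le2u$. Let $\nu$ be the
hyperbolic measure scaled to mass one. The bound $\lambda_1\ge\lambda$ of Kim and
Sarnak \cite{KS} gives, for smooth $g$ on $X$ with $\int g\,d\nu=0$,
\begin{equation}\label{eq:gap}
 \int_X|\nabla g|^2\ \ge\ 4\pi u\lambda\int_X|g|^2\,d\nu .
\end{equation}
The left side is the conformally invariant Dirichlet integral.

\begin{theorem}\label{thm:bundle}
Let $E\ne0$ be a semistable bundle on $X$ of slope at most $ku$, and suppose that
$h^0(E)\ge R\rk E$ with $R>0$. Let $t_0\ge t_1\ge\dots\ge0$ be real numbers, almost
all zero. Then
\begin{equation}\label{eq:bundle}
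 \lambda\Big(\sum_jt_j^2-\frac1R\big(\sum_jt_j\big)^2\Big)
 \ \le\ \sum_{n\ge1}n(n-1+k)(t_{n-1}-t_n)^2 .
\end{equation}
\end{theorem}

For $t=(1,0,0,\dots)$ this is the method of Bourguignon, Li and Yau \cite{BLY}, which
was extended to bundles in \cite{AGL}; for a pencil it gives Abramovich's bound. Ros
\cite{Ros} and Karpukhin and Vinokurov \cite{KaVi} added the tangent line of a
projective curve to the test function, which corresponds to $t=(t_0,t_1,0,\dots)$.
We use the whole osculating flag.

\begin{proof}
We have $k\ge0$ because $E$ has a section. Put $w_n=t_{n-1}-t_n$ and
$\bar t=\sum t_j/R$.

\emph{The flag.} For a subspace $0\ne V\subseteq H^0(E)$, let
$\cK_n\subseteq V\otimes\cO_X$ be the subbundle whose fibre at a general $x$ consists
of the sections vanishing to order at least $n$ at $x$. Taking leading terms embeds
$\cK_j/\cK_{j+1}$ in $E\otimes K_X^j$. So its rank $c_j$ is at most $\rk E$, and
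semistability gives
\begin{equation}\label{eq:plucker}
 -\deg\cK_n\le u\sum_{j<n}c_j(k+2j).
\end{equation}
Differentiation with respect to $x$ maps $\cK_n$ into $\cK_{n-1}$ and multiplies the
leading coefficient by $-n$. Hence $c_0\ge c_1\ge\cdots$, and $c_0>0$. Define
\[ m(V)=\frac1{\dim V}\sum_jc_jt_j
      =\sum_nw_n\Big(1-\frac{\rk\cK_n}{\dim V}\Big). \]
This takes finitely many values. Among the $V$ that minimize it, fix one of least
dimension. Then $m:=m(V)\le m(H^0(E))\le\bar t$, and $m(V')>m$ for
$0\ne V'\subsetneq V$.

Given a Hermitian metric on $V$, let $\Pi_n(x)$ be the orthogonal projection onto
$\cK_n(x)^\perp$, and put $T=\sum_nw_n\Pi_n$. Then $T(x)$ acts as $t_j$ on the
orthogonal complement $G_j$ of $\cK_{j+1}(x)$ in $\cK_j(x)$.

\emph{Balancing.} We claim that $\int T\,d\nu=m\cdot\mathrm{id}$ for some metric. Fix
a metric $H_0$. On the metrics $H$ with the same determinant, consider
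\[ \Psi(H)=\sum_nw_n\int_X\log\frac{\det H|_{\cK_n(x)}}{\det H_0|_{\cK_n(x)}}\,d\nu(x).\]
Let $S\ne0$ be traceless and $H_0$-self-adjoint, with eigenvalues $s_1<\dots<s_l$,
and let $V_i$ be the sum of its first $i$ eigenspaces. Along the ray
$H_0(e^{yS}\cdot,\cdot)$ each integrand is the logarithm of a positive combination of
exponentials in $y$. So $\Psi$ is convex there, and as $y\to\infty$ its slope tends to
\[ \sum_{i<l}(s_{i+1}-s_i)\,\dim V_i\,\big(m(V_i)-m\big)>0 . \]
The closed star-shaped set $\{\Psi\le0\}$ therefore contains no ray, so it is compact
and $\Psi$ has a minimum. At the minimum, the derivative in a traceless self-adjoint
direction $S$ is $-\Tr(S\int T\,d\nu)$. Thus $\int T\,d\nu$ is scalar, and taking
traces proves the claim.

\emph{The energy.} Use this metric, and the Hilbert--Schmidt norm on $\End V$. The
curvature formula for a subbundle of a trivial bundle gives
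$\int|\nabla\Pi_n|^2=-4\pi\deg\cK_n$. Since differentiation lowers the flag by one
step, $d\Pi_n$ has non-zero blocks only between $G_n$ and $G_{n-1}$. The $d\Pi_n$ are
therefore pointwise orthogonal. Apply (\ref{eq:gap}) to the entries of
$T-m\cdot\mathrm{id}$ and use (\ref{eq:plucker}):
\[ \lambda\sum_jc_jt_j(t_j-m)\le\sum_nw_n^2\sum_{j<n}c_j(k+2j). \]
As $m\le\bar t$, we obtain $\sum c_jg_j\le0$, where
\[ g_j=\lambda t_j(t_j-\bar t)-(k+2j)\sum_{n>j}w_n^2 . \]

\emph{Removing the $c_j$.} Put $\Sigma_l=\sum_{j\ge l}g_j$. For $l\ge1$,
\[ \Sigma_l\le\lambda\sum_{j\ge l}t_j^2-\sum_{n>l}(n-l)(n+l-1+k)w_n^2
   \le\frac14\sum_{j\ge l}t_j^2-\sum_{n>l}(n-l)^2w_n^2\le0 . \]
The last step is the Hardy--Copson inequality
$\sum_{i\ge1}(\sum_{n\ge i}y_n)^2\le4\sum_{n\ge1}n^2y_n^2$
\cite[Theorem 331]{HLP} with $y_n=w_{n+l}$. Consequently
\[ 0\ge\sum_jc_jg_j=c_0\Sigma_0+\sum_{l\ge1}(c_l-c_{l-1})\Sigma_l\ge c_0\Sigma_0 .\]
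The inequality $\Sigma_0\le0$ is (\ref{eq:bundle}).
\end{proof}

\begin{corollary}\label{cor:bundle}
Let $E\ne0$ be a semistable bundle on $X$.
\begin{enumerate}
\item If $h^0(E)\ge10\rk E$, then the slope of $E$ exceeds $0.2424\,u$.
\item For $0<k<25/64$ there is an $R(k)$, independent of $X$ and $E$, such that
$h^0(E)<R(k)\rk E$ if the slope of $E$ is at most $ku$.
\end{enumerate}
\end{corollary}

\begin{proof}
For item 1 take $t=(286,40,16,8,4,2,1,0,\dots)$. Then (\ref{eq:bundle}) reads
\[ \frac{975}{4096}\Big(83737-\frac{357^2}{10}\Big)\le61957\,k+1880 . \]
The left side exceeds $16898.7$. For $k=0.2424$ the right side is below $16898.4$.

For item 2 let $\tau_0=1$ and $\tau_n=\tau_{n-1}(n-1+k)/n$. This sequence decreases,
and it is square summable because $\tau_n=O(n^{k-1})$. By induction,
\[ n(n-1+k)(\tau_{n-1}-\tau_n)=k(1-k)\sum_{j<n}\tau_j . \]
Multiply by $\tau_{n-1}-\tau_n$ and sum over $n$. It follows that for
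$t_j=\max(\tau_j-\tau_J,0)$ the right side of (\ref{eq:bundle}) is at most
$k(1-k)\sum\tau_j^2$. Since $k(1-k)<\lambda$, this is less than $\lambda\sum t_j^2$
for large $J$. Then (\ref{eq:bundle}) fails for large $R$.
\end{proof}

\section{Families of points below the gonality}\label{sec:families}

From now on $X=X_1(N)$, $J=J_1(N)$ and $u=\mu(N)/12$. For an abelian subvariety
$A\subseteq J$, let $\alpha\colon X\to J\to\hat A$ be the Abel--Jacobi map based at a
rational cusp, followed by the dual of the inclusion. Let $\cP$ be the pull-back to
$A\times X$ of the Poincar\'e bundle. We choose the sign of $\alpha$ so that the
restriction $\cP_t$ of $\cP$ to $\{t\}\times X$ has class $t$.

\begin{definition}
A \emph{family of degree $d$} consists of an abelian subvariety $0\ne A\subseteq J$
with $A(\Q)$ Zariski dense and an effective divisor $\cD$ on $A\times X$, both over
$\Q$, such that
\[ \cO(\cD)\cong(\xi\boxtimes L)\otimes\cP,\qquad \mathrm{pr}_{A*}\cO(\cD)=\cO_A, \]
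with $\xi$ ample and $\deg L=d$, and such that $\cD$ contains no fibre $A\times\{x\}$.
We write $\Theta_x$ for the divisor that $\cD$ cuts on $A\times\{x\}$, and put
$a=\dim A$ and $\chi=h^0(\xi)$.
\end{definition}

\begin{lemma}\label{lem:family}
If $\delta(N)<\gon(N)$, then there is a family of degree $d\le\delta(N)$.
\end{lemma}

\begin{proof}
The places of degree $\delta(N)$ have $h^0=1$, so their classes are distinct. By
Faltings \cite{Fal}, some of these classes are dense in a translate $L+A$ with
$A\ne0$. Over the generic point $t$ of $A$, the bundle $L\otimes\cP_t$ then has a
unique effective divisor. Let $\cD$ be its closure. Delete the components
$A\times\{x\}$ and change $L$ accordingly. All components of $\cD$ dominate $A$, which
gives the assertion on $\mathrm{pr}_{A*}$. If $\xi$ were not ample, all $\Theta_x$
would be invariant under one abelian subvariety of positive dimension. So would $\cD$,
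which is impossible because its fibres over $A$ have distinct classes.
\end{proof}

Fix a family. In the rest of this section we work over $\C$. For an ample $\eta$ on
$A$ let $\rho_\eta\colon A\to\hat A$ be the associated isogeny. Let $\hat\xi$ be the
rational numerical class on $\hat A$ with $\rho_\xi^*\hat\xi=\xi$, and put
\[ b=\deg\alpha^*\hat\xi\ge0 . \]
The following computation is due to Mukai \cite{Muk}.

\begin{lemma}\label{lem:mukai}
Let $\cF=(\eta\boxtimes M)\otimes\cP^e$, where $\eta$ is numerically $n\xi$ with
$n\ge1$. Let $\pi\colon\tilde X\to X$ be the pull-back of $\rho_\eta$ along $e\alpha$,
with induced map $\tilde\alpha\colon\tilde X\to A$. Put $H=\tilde\alpha^*\eta$ and
$E=\mathrm{pr}_{X*}\cF$. Then $H$ is numerically the pull-back of a class of degree
$e^2b/n$ on $X$, and
\[ \pi^*E\cong(\pi^*M\otimes H^{-1})^{\oplus n^a\chi}. \]
So $E$ is semistable of rank $n^a\chi$ and slope $\deg M-e^2b/n$.
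\end{lemma}

\begin{proof}
Numerically $\eta=\rho_\eta^*\hat\xi/n$, which gives the class of $H$. The Poincar\'e
bundle pulls back under $1\times\rho_\eta$ to
$(p_1+p_2)^*\eta\otimes p_1^*\eta^{-1}\otimes p_2^*\eta^{-1}$. Hence on
$A\times\tilde X$ the bundle $\cF$ becomes the pull-back of
$\eta\boxtimes(\pi^*M\otimes H^{-1})$ under the automorphism
$(t,y)\mapsto(t+\tilde\alpha(y),y)$.
\end{proof}

For $\cF=\cO(\cD)$ the bundle $E$ has a section, so $b\le d$.

\subsection{Bundles from one divisor}

The next proof uses the convexity of the continuous rank function of Barja, Pardini
and Stoppino \cite{BPS}, in an elementary form.

\begin{prop}\label{prop:one}
For integers $n\ge2$ and $j\ge0$ there is a semistable bundle $E$ on $X$ of slope
$d+jb/n$ with
\[ h^0(E)/\rk E\ge1+j\big(1-(1-1/n)^a\big). \]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:mukai} to $\cF=(\xi^n\boxtimes L)\otimes\cP$. We have
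$\pi_*\cO_{\tilde X}=\bigoplus_{t\in G}\cP_t$ with $G=\ker\rho_{\xi^n}$. Put
$h_j=h^0(\pi^*L\otimes H^j)/\#G$. Every $L\otimes\cP_t$ has a section, so $h_0\ge1$.

The bundle $\cF\otimes\mathrm{pr}_X^*\cP_t$ is a translate of $\cO(\cD)$, tensored
with a bundle from $A$ that is numerically $(n-1)\xi$. Since
$\mathrm{pr}_{A*}\cO(\cD)=\cO_A$, its space of sections has dimension $(n-1)^a\chi$.
Summing over $t\in G$ and using the lemma gives $h_{-1}=(1-1/n)^a$.

As $n\ge2$, the bundle $H$ has two sections without common zero. For any line bundle
$M$ on $\tilde X$ they give an exact sequence
$0\to M\otimes H^{-1}\to M^{\oplus2}\to M\otimes H\to0$. So $h_j$ is convex in $j$,
and $h_j\ge h_0+j(h_0-h_{-1})$. Take $E=\pi_*(\pi^*L\otimes H^j)$. It is semistable
because $\pi^*E$ is a sum of numerically equivalent line bundles.
\end{proof}

\subsection{Bundles from a sum of two divisors}

Let $\vartheta$ be the section that defines $\cD$. Since $\cP$ is additive in the
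first variable, the theorem of the cube gives
\begin{equation}\label{eq:product}
 \vartheta(v+w,x)\,\vartheta(v-w,x)=\sum_is_i(v,x)\,e_i(w),
\end{equation}
where the $e_i$ are a basis of $H^0(A,\xi\otimes[-1]^*\xi)$ and
$s_i\in H^0(A\times X,\cO(2\cD))$.

\begin{definition}
The \emph{width} $r$ of the family is the dimension over $\C(A)$ of the span of the
$s_i$.
\end{definition}

For each fixed $v$, the tensor (\ref{eq:product}) in $x$ and $w$ has rank at most $r$.
The inequality $r\ge2$ is what lies behind (\ref{eq:frey}).

\begin{prop}\label{prop:two}
For every integer $m\ge1$ there is a semistable bundle $E$ on $X$ of slope
$2(d-b)+2b/(2m^2+1)$ with $h^0(E)/\rk E\ge r/(2m^2+1)^a$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:mukai} to $\cF=([m]\times1)^*\cO(2\cD)\otimes\mathrm{pr}_A^*\xi$,
for which $n=2m^2+1$, $e=2m$ and $M=L^2$. Choose $r$ of the $s_i$ that are independent
over $\C(A)$. They remain so after pull-back by $[m]$. Multiplying them by a basis of
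$H^0(\xi)$ gives $r\chi$ independent sections of $\cF$.
\end{proof}

The first construction is strong when $b$ is small and the second when $b$ is large.
Together they cover the range $d\le\mu(N)/60$.

\begin{prop}\label{prop:bounded}
There is an absolute constant $C$ such that $a\le C$ if $d\le\mu(N)/36$, and
$r\le C$ if $d\le\mu(N)/60$.
\end{prop}

\begin{proof}
Let $d\le u/3$ and $a\ge2$. Proposition~\ref{prop:one} with $n=a$ and
$j=\lfloor a/8\rfloor$ gives slope at most $9d/8\le3u/8$ and $h^0/\rk\ge1+j/2$. Since
$3/8<25/64$, Corollary~\ref{cor:bundle}(2) bounds $j$ and hence $a$.

Now let $d\le u/5$. Proposition~\ref{prop:one} with $n=2$ and $j=18$ gives slope
$d+9b$ and $h^0/\rk\ge10$. By Corollary~\ref{cor:bundle}(1) we have $d+9b>0.2424\,u$,
so
\[ d-b<(10d-0.2424\,u)/9<0.19529\,u . \]
For $m=100$ the slope in Proposition~\ref{prop:two} is therefore below
$(0.39058+0.00002)\,u=0.3906\,u$. As $25/64=0.390625$,
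Corollary~\ref{cor:bundle}(2) gives $r<20001^aR(0.3906)$.
\end{proof}

\section{Maps of small degree to abelian varieties}\label{sec:maps}

\begin{definition}
A \emph{parametrization} is a $\Q$-morphism $\beta\colon X\to Z$ to a principally
polarized abelian variety over $\Q$, whose projection to each $\Q$-isotypic factor of
$Z$ is non-constant. Its degree is the degree of the pull-back of the polarization.
\end{definition}

\subsection{Families of bounded width}

We have no bound for $\chi$, so $\alpha$ itself may have very large degree. The
following proposition replaces it.

\begin{prop}\label{prop:param}
A family of degree $d$ and width $r$ yields a parametrization $\beta\colon X\to Z$ with
$\dim Z\le C(r)$ and $\deg\beta\le C(r)\,d$, such that $A$ is an isogeny factor of $Z$
over $\Q$. Here $C(r)$ depends only on $r$.
\end{prop}

We will show that $\alpha$ extends to an intersection of quadrics in a projective
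space of bounded dimension, and then apply the next lemma.

\begin{lemma}\label{lem:alb}
Let $Y_0\subseteq\P^s_\Q$ be cut out by quadrics and let $\gamma\colon X\to Y_0$ be a
$\Q$-morphism. Then there are, over $\Q$, a smooth geometrically irreducible locally
closed $Y\subseteq Y_0$ containing $\gamma(x)$ for almost all $x$, a polarized abelian
variety $B$, and a morphism $Y\to B$ with the following properties. Over $\C$ it is the
Albanese map of a smooth compactification of $Y$. Moreover $\dim B\le C(s)$, and the
induced map $X\to B$ has degree at most $C(s)\deg\gamma^*\cO(1)$.
\end{lemma}

\begin{proof}
All such $Y_0$ are fibres, over rational points, of one closed subscheme
$\mathcal Y\subseteq\P^s\times T$ with $T$ of finite type over $\Q$. We claim that
$\mathcal Y$ is a finite union of locally closed subschemes $U$ such that:
\begin{itemize}
\item $U\to T$ factors through an affine $T'$ that is quasi-finite over $T$, and $U$ is
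open in a smooth projective $T'$-scheme with geometrically connected fibres;
\item the relative Albanese torsor of that scheme is embedded in a projective space
over $T'$, and the map from $U$ to it is given by forms of some degree $e$ in the
coordinates of $\P^s$.
\end{itemize}
Indeed, take an integral closed subscheme of $\mathcal Y$. Its generic fibre over its
image in $T$ is generically a geometrically irreducible variety over a finite extension
of the function field of that image. Resolve singularities, embed the Albanese torsor,
and spread out. This gives a dense open $U$ as required, and the claim follows by
noetherian induction.

The generic point of $X$ maps to one such $U$. Its image in $T'$ is rational, since
$\Q$ is algebraically closed in $\Q(X)$. Let $Y$ be the fibre of $U$ there. The map
from $X$ to the Albanese torsor has degree at most $e\deg\gamma^*\cO(1)$, and a
rational cusp trivializes the torsor. There are finitely many $U$, so $e$ and $\dim B$
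are bounded in terms of $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:param}]
For $y,z\in A(\Q)$ consider the section $\vartheta(w-y,x)\,\vartheta(z-w,x)$. Up to a
translation in $w$ it is a specialization of (\ref{eq:product}), so it is a tensor of
rank at most $r$. It defines a $\Q$-morphism of degree $2d$ from $X$ to a linear system
$\Lambda_{yz}$ on $A$ of dimension less than $r$. This morphism sends $x$ to
$G_{yz}(x)$, the sum of the two divisors $y+\Theta_x$ and $z-\Theta_x$. For
$c\in A(\Q)$ we have an equality of divisors
\begin{equation}\label{eq:four}
 G_{00}+G_{cc}=G_{0c}+G_{c0}.
\end{equation}
The divisor $G_{cc}(x)$ is the translate of $G_{00}(x)$ by $c$. As $A(\Q)$ is dense, we
can choose $c$ so that these two have no common component for one $x$, and hence for
almost all $x$.

Let $Y_0\subseteq\Lambda_{00}\times\Lambda_{cc}\times\Lambda_{0c}\times\Lambda_{c0}$ be
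the set of all quadruples of divisors that satisfy (\ref{eq:four}). The condition says
that two products of sections are proportional, so it is multilinear. Thus $Y_0$ is a
linear section of a Segre variety in $\P^{r^4-1}$, and it is cut out by quadrics. Apply
Lemma~\ref{lem:alb} to the map $\gamma\colon X\to Y_0$, which has degree $8d$.

Let $Y^\circ\subseteq Y_\C$ be the open set where $G_{00}$ and $G_{cc}$ have no common
component. It contains $\gamma(x)$ for almost all $x$. By (\ref{eq:four}), at each point
of $Y^\circ$ there is exactly one effective divisor $P$ with
\[ P\le G_{00},\qquad P\le G_{0c}\le P+G_{cc}. \]
At $\gamma(x)$ it is $\Theta_x$. These are closed conditions, and effective divisors of
bounded degree on $A$ form a projective scheme. So the graph of $P$ is proper and
bijective over the smooth variety $Y^\circ$, and $P$ is a morphism. Taking the class of
$\cO(P)\otimes\xi^{-1}$ gives a morphism $Y^\circ\to\hat A$ whose composite with
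$\gamma$ is $\alpha$. It factors through the Albanese variety $B_\C$.

Let $B'$ be the image of $J$ in $B$; after a translation, $X$ maps into $B'$. We have
shown that the surjection $J\to\hat A$ kills the kernel of $J\to B'$. So $\hat A$ is a
quotient of $B'$ over $\Q$. Give $B'$ the polarization induced from $B$. Zarhin's trick
\cite[Remark 16.12]{Mil} provides a $\Q$-isogeny from $(B')^8$ to a principally
polarized $Z$ which pulls the polarization of $Z$ back to the product polarization. Let
$\beta$ be the map $X\to B'\to(B')^8\to Z$ through the first factor. It has the same
degree as $X\to B$, and it is a parametrization because $X$ generates $B'$.
\end{proof}

\subsection{Small degree forces small level}

For an elliptic curve, the modular degree is large compared with the conductor because
the Faltings height is large; see Watkins \cite{Wat}. We need a version of this for
abelian varieties that allows oldforms.

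\begin{prop}\label{prop:level}
For every $C_0$ there is a $C$ with the following property. Let $N\ge5$ and let
$\beta\colon X\to Z$ be a parametrization with $\dim Z\le C_0$ and $\deg\beta\le C_0u$.
Then each $\Q$-simple factor of $Z$ is isogenous to some $A_f$ with $N_f\mid N$ and
$N_f\le C(N/\phi(N))^C$.
\end{prop}

\begin{proof}
Implied constants may depend on $C_0$. Let $h_F$ be the Faltings height of the N\'eron
model of $Z$ over $\Z$, and put $h=\max(2,h_F)$. We use the following known results.
\begin{enumerate}
\item[(a)] The simple factors of $J$ are the $A_f$ with $N_f\mid N$, and
$\End_\Q(A_f)\otimes\Q=K_f$ has degree $\dim A_f$. The $A_f$-isotypic part of
$S_2(\Gamma_1(N))$ is spanned by the $f^\sigma(m\tau)$ with $m\mid N/N_f$, and $K_f$
acts on these forms through the embedding $\sigma$ \cite{DI,Rib}.
\item[(b)] If $A_f$ is a factor of $Z$, then $\log N_f\ll h$. Indeed, the logarithm of
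the product of the bad primes of $Z$ is $O(h)$ by \cite[Theorem 1.1]{Paz}, conductor
exponents are bounded in terms of the dimension \cite{BK}, and $A_f$ has conductor
$N_f^{\dim A_f}$ \cite{Car}.
\item[(c)] The discriminant of $\End(Z_{\overline\Q})$ for the Rosati form
$\Tr(\varphi\psi^\dagger)$ is at most $h^{O(1)}$ \cite{MW}.
\item[(d)] With $\|f\|^2=\int_X|f|^2dx\,dy$, a normalized newform satisfies
$\|f\|^2\gg_\varepsilon uN_f^{-\varepsilon}$ \cite{HL}.
\end{enumerate}
By (a), every simple factor of $Z$ is isogenous to some $A_f$ with $N_f\mid N$.

Give $\Lie Z_\C$ the Hermitian norm of the polarization, and let $\Lambda\subset\Lie Z$
be the Lie algebra of the N\'eron model. Since $Z(\C)$ has volume one, the definition of
$h_F$ gives
\begin{equation}\label{eq:height}
 h_F=\log|\det(v_1,\dots,v_{\dim Z})|+O(1)
\end{equation}
for a basis $v_i$ of $\Lambda$, written in unitary coordinates. We will bound $h$ by
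finding short vectors in $\Lambda$.

\emph{Short endomorphisms.} The Rosati form is integral and positive definite. By (c)
and Minkowski's second theorem, $\End(Z_{\overline\Q})\otimes\Q$ is spanned by
endomorphisms of norm at most $h^{O(1)}$. The Galois group acts isometrically through a
finite group of bounded order. Summing over that group, we obtain a basis of
$\End_\Q(Z)\otimes\Q$ consisting of endomorphisms $\varphi_i$ of Rosati norm at most
$h^{O(1)}$. Their operator norms on $\Lie Z_\C$, and their Gram determinant $\Delta$,
are then also at most $h^{O(1)}$.

Let $e$ be the central idempotent of the $A_f$-isotypic factor. The trace of
$e\varphi_i^\dagger$ is the trace of $\varphi_i^\dagger$ on a sublattice of
$H_1(Z(\C),\Z)$, so it is an integer. By Cramer's rule $\Delta e\in\End_\Q(Z)$.

\emph{One short vector in $e\Lie Z$.} Use the model of $X$ that classifies embeddings
of $\mu_N$. It is $\Q$-isomorphic to the usual one, it is smooth over $\Z$, and the Tate
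curve gives a $\Z[[q]]$-point at $\infty$ \cite{DI}. Translate so that
$\beta(\infty)=0$. By the N\'eron property, $\beta_e=\Delta e\circ\beta$ gives a
$\Z[[q]]$-point of the formal group. This point is non-zero because $\beta$ is a
parametrization. Its leading term is $vq^n$ with $0\ne v\in\Lambda\cap e\Lie Z$.

The centre $K_f$ of $e\End_\Q(Z)\otimes\Q$ acts by normal operators. So the dual of
$e\Lie Z_\C$ has an orthonormal basis of eigenvectors for $K_f$. Let $\omega$ be one of
them with $\omega(v)\ne0$, and write $\beta_e^*\omega=F\,dq/q$. Then
\[ F=n\,\omega(v)\,q^n+\cdots,\qquad \|F\|^2\ll\Delta^2\deg\beta\ll\Delta^2u . \]
By (a), $F$ is a combination of the $f^\sigma(m\tau)$ with $m\mid N/N_f$, for a single
$\sigma$. In particular $n\mid N$. Also $a_{mm'}(F)=a_m(F)a_{m'}(f^\sigma)$ when
$m\mid N^\infty$ and $(m',N)=1$. By Rankin's formula, the squared norm of a form in
$S_2(\Gamma_1(N))$ is a fixed multiple of the residue of $\sum|a_m|^2m^{-s}$ at $s=2$.
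Therefore
\[ |\omega(v)|^2\le\sum_{m\mid N^\infty}\frac{|a_m(F)|^2}{m^2}
 =\frac{\|F\|^2}{\|f^\sigma\|^2}\sum_{m\mid N^\infty}\frac{|a_m(f^\sigma)|^2}{m^2}. \]
The last sum is at most $\prod_{p\mid N}\sum_{i\ge0}(i+1)^2p^{-i}\le(N/\phi(N))^4$. With
(d) we get
\[ |v|\ll_\varepsilon\Delta\,N_f^{\varepsilon}\,(N/\phi(N))^2 . \]

\emph{Conclusion.} If $A_f$ has multiplicity $l$ in $Z$, then $e\Lie Z$ is a module of
dimension $l$ over $K_f$ for the matrix algebra $M_l(K_f)$. It is therefore simple, and
the vectors $\varphi_iv\in\Lambda$ span it. Do this for all $e$, and apply Hadamard's
inequality to (\ref{eq:height}). With (b) we obtain
\[ h\le O(\log h)+O(\varepsilon h)+O\big(\log(N/\phi(N))\big)+O_\varepsilon(1). \]
For a small fixed $\varepsilon$ this gives $h\ll1+\log(N/\phi(N))$. Now apply (b) again.
\end{proof}

\section{Points of degree less than $\mu(N)/60$}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
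Lemma~\ref{lem:family} gives a family of degree $d\le\delta(N)$. All simple factors of
$A$ have positive rank. In particular $J(\Q)$ is infinite, so $N>12$, and
$d<\mu(N)/36$ by Lemma~\ref{lem:gon}(1). Item 1 now follows from
Proposition~\ref{prop:bounded}.

If $\delta(N)\le\mu(N)/60$, the same proposition bounds the width. Then
Proposition~\ref{prop:param} gives a parametrization to which
Proposition~\ref{prop:level} applies with an absolute $C_0$. This proves item 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume that $M$ is prime to $30$. Then $\gon(N)=\mu(N)/60$ by
Lemma~\ref{lem:gon}. If $\delta(N)$ were smaller, Theorem~\ref{thm:main} would give an
$A_f$ of positive rank with $N_f\mid N$ and $N_f\le C(M/\phi(M))^C$, for a suitable
absolute $C$. The hypothesis on $M$ forces $N_f\mid50$. But $J_1(50)(\Q)$ is finite
\cite[Lemma 1]{DvH}.

For the density, let $z\ge2^CC$. The integers $M$ without prime factors up to $z$ have
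positive density. The mean of $\log(M/\phi(M))$ over them is $O(\sum_{p>z}p^{-2})$. So
for large $z$ at least half of them satisfy $M/\phi(M)\le2$, and these meet the
hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prime}]
If $\delta(p)<\mu(p)/60$, then $\delta(p)<\gon(p)$ by Lemma~\ref{lem:gon}(3). Every
factor of $J_1(p)$ has level $p$, so Theorem~\ref{thm:main} bounds $p$.
\end{proof}

\begin{remark}[Limits of the method]
We have not computed the constants $C$. Under Selberg's conjecture $\lambda_1\ge1/4$,
the same proofs allow $1/2$ in place of $25/64$ in Corollary~\ref{cor:bundle}, and $48$
in place of $60$ in Theorem~\ref{thm:main}. Indeed, for $d\le u/4$
Proposition~\ref{prop:one} forces $b\gg u$, and the slope in Proposition~\ref{prop:two}
then stays away from $u/2$.

Even $\mu(p)/48$ is below the upper bound of about $11\mu(p)/420$ for $\gon(p)$. So we
do not prove that $\delta(p)=\gon(p)$ for all large primes. By
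Theorem~\ref{thm:main}, this equality can fail only if there is a newform of level $p$
with positive rank and with coefficient field of absolutely bounded degree.
\end{remark}

\end{document}
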